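# Irreducibility of the moduli space of principal bundles on abelian surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a complex simple Lie group. We prove that the moduli space of stable principal $G$-bundles on an abelian surface is irreducible, for every polarization and every topological type of instanton number $k\ge 1$. The only exception is the classical one: the space is empty for untwisted bundles with $k=1$ when $G$ has type $A$ or $C$.

We start with a product of elliptic curves. There every component of the moduli space dominates a space of spectral data, and the bundles with given general spectral data form a connected family. Hyperkähler rotation carries the result to all generic polarizations. A bound on the rank of the symplectic form then covers the polarizations that lie on walls.

## 1. Introduction

We work over $\mathbb C$. Let $X$ be an abelian surface and $G$ a connected complex Lie group with simple Lie algebra $\mathfrak g$ and dual Coxeter number $h^\vee$. A principal $G$-bundle $P$ on $X$ has two topological invariants:
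$$w(P)\in H^2(X,\pi_1(G)),\qquad k(P)=\frac{c_2(\operatorname{ad}P)}{2h^\vee}\in\mathbb Q .$$
The first is the obstruction to lifting $P$ to the universal cover of $G$. The second is the instanton number. Its class modulo $\mathbb Z$ depends only on $w$, and it is an integer if $w=0$. We call $(w,k)$ a *type* if some topological bundle has these invariants.

Given a polarization $H$, the stable bundles of type $(w,k)$ have a moduli space $\mathfrak M_H(w,k)$. We ask whether any two of them can be deformed into each other. For vector bundles and a generic polarization the answer is known to be yes (see section 2.1). In section 4 we prove the following for all simple groups.

**Theorem II.** *Let $H$ be any polarization of an abelian surface $X$, and let $(w,k)$ be a type with $k\ge1$. If $G$ has type $A$ or $C$ and $(w,k)=(0,1)$, then $\mathfrak M_H(w,k)$ is empty. In all other cases it is nonempty and irreducible, of dimension $2h^\vee k$.*

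Here $B_2=C_2$ and $D_3=A_3$. For simply connected $G$ the theorem covers every positive instanton number. Other groups can have types with $0<k<1$, and we prove nothing about those.

The proof rests on a connectivity result for bundles on a product of elliptic curves, which is theorem I of section 3.

Stable bundles correspond to anti-selfdual (ASD) connections with finite stabilizer. In that language the result reads as follows.

**Theorem 1.1.** *Consider a bundle with compact connected simple structure group and instanton number $k\ge1$ on an oriented four-torus with any flat metric. Its moduli space of ASD connections with finite stabilizer is connected. It is empty only if the group has type $A$ or $C$ and $(w,k)=(0,1)$.*

## 2. Preliminaries

We fix the following notation.

- $\widetilde G\to G$ is the universal cover, with kernel $Z=\pi_1(G)$.
- $T\subset\widetilde G$ is a maximal torus, of rank $r$ and with Lie algebra $\mathfrak t$.
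- $\Phi$ is the set of roots and $W$ is the Weyl group.
- $\Lambda$ is the coroot lattice and $\Lambda_G$ is the cocharacter lattice of $T/Z$, so $\Lambda_G/\Lambda=Z$.

### 2.1 Moduli space of principal bundles

Let $X$ be a complex 2-torus with Kähler class $H$. A *rational reduction* of $P$ is a reduction to a proper parabolic subgroup $Q$, defined outside a finite set. It gives a saturated subsheaf $\mathcal Q\subset\operatorname{ad}P$. We call $\zeta=c_1(\mathcal Q)$ the *class* of the reduction.

**Definition 2.1.** $P$ is *$H$-stable* (resp. *semistable*) if $\zeta\cdot H<0$ (resp. $\le0$) for every rational reduction.

We use the following facts, which hold for reductive groups as well.

If $P$ is semistable, so is $\operatorname{ad}P$ [AB]. If $P$ is stable, then $H^0(\operatorname{ad}P)$ is the center of the Lie algebra [BG]. For simple $G$, the Kobayashi–Hitchin correspondence [RS, AB, LT] identifies the space of stable bundles with the space of ASD connections with finite stabilizer. It is a homeomorphism: since $H^0(\operatorname{ad}P)=0$, the connection depends continuously on $P$ by the implicit function theorem.

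Now let $X$ be projective. A *polarization* is an ample class in $\operatorname{NS}(X)_{\mathbb R}$. We regard $\mathfrak M_H(w,k)$ as an open substack of the stack of $G$-bundles; see [GS] for its coarse space. By Serre duality $H^2(\operatorname{ad}P)=0$. So it is a smooth Deligne–Mumford stack of dimension $-\chi(\operatorname{ad}P)=2h^\vee k$, and it is irreducible as soon as it is connected.

Fix a nonzero holomorphic 2-form $\sigma$ on $X$. A family $\mathcal V$ of vector bundles over a smooth variety $S$, with Kodaira–Spencer map $\kappa$, defines Mukai's 2-form [M2]
$$\tau_{\mathcal V}(v,v')=\int_X\operatorname{tr}(\kappa v\cup\kappa v')\wedge\sigma .$$
Up to a universal constant, this is the image of $\sigma$ under the correspondence $\operatorname{ch}_2(\mathcal V)$ [HL, Chapter 10]. If $S\to\mathfrak M_H(w,k)$ is étale, then $\tau_{\operatorname{ad}P}$ is nondegenerate, again by Serre duality.

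Moduli spaces of vector bundles on any surface are irreducible for large $c_2$ [GL, O]. On an abelian surface with a generic polarization no such bound is needed [Y, KLS]. These results concern groups of type $A$. For other groups, Balaji [Ba] proved that stable bundles exist for large $c_2$. The empty case of theorem II comes from the Fourier–Mukai or Nahm transform [M1, BvB].

**Definition 2.2.** A *wall* is a hyperplane $\zeta^\perp$ in the ample cone, where $\zeta\in\operatorname{NS}(X)$ and $0<-\zeta^2\le 2h^\vee k\dim G$.

The walls are locally finite [HL, 4.C], and they control stability as they do for vector bundles.

**Lemma 2.3.** *Suppose that every wall meeting the segment $[H_0,H_1]$ contains $H_0$. Then an $H_0$-stable bundle of type $(w,k)$ is $H_1$-stable.*

*Proof.* Put the segment in the interior of a polytope with ample vertices. At each vertex, the degrees of subsheaves of $\operatorname{ad}P$ are bounded above. Hence only finitely many classes of reductions are nonnegative somewhere on the segment.

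If $P$ is not $H_1$-stable, there is therefore a first point $H_t$ at which $\zeta\cdot H_t=0$ for some reduction. Then $P$ is $H_t$-semistable, so $\mathcal Q$ and $\operatorname{ad}P/\mathcal Q$ are semistable of degree zero. Their Bogomolov inequalities give $c_2(\operatorname{ad}P)\ge-\zeta^2/\dim G$. Since $\zeta\cdot H_0<0$, the Hodge index theorem gives $\zeta^2<0$. So $\zeta^\perp$ is a wall that meets the segment and misses $H_0$, a contradiction. $\square$

In particular, each real polarization has the same stable bundles of type $(w,k)$ as some rational one.

### 2.2 Principal bundles on an elliptic curve

Let $E$ be an elliptic curve and $\mathcal B$ the stack of $\widetilde G$-bundles on $E$. Its Picard group is generated by a line bundle $\mathcal L$ with $\mathcal L^{2h^\vee}=\det R\Gamma(\operatorname{ad})^{-1}$ (see [LS, D]).

Put $\widehat E=\operatorname{Pic}^0(E)$, and let $Y=\widehat E\otimes\Lambda$ be the variety of $T$-bundles of degree zero. The bundle $\mathcal L$ induces an ample $W$-linearized bundle $\Theta$ on $Y$. Let $\widehat Y$ be the affine cone over $(Y,\Theta)$, and put $\mathbb A=\widehat Y/W$.

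**Theorem 2.4** (Looijenga [Lo], Friedman–Morgan [FM], Davis [D]).

*(a) $\mathbb A$ is an affine space of dimension $r+1$. The weights $g_0,\dots,g_r$ of $\mathbb C^*$ on it are positive and add up to $h^\vee$. They all equal $1$ in types $A$ and $C$.*

*(b) Restriction to $Y$ identifies $\bigoplus_m H^0(\mathcal B,\mathcal L^m)$ with the coordinate ring of $\mathbb A$. The common zero locus of the sections of positive degree is the locus of unstable bundles.*

*(c) The semistable locus of $\mathcal B$ has good quotient $Y/W$.*

Let $\widehat{\mathcal B}$ be the stack of bundles $\xi$ together with a nonzero vector of $\mathcal L_\xi^{-1}$. By (b) there is a map $\theta:\widehat{\mathcal B}\to\mathbb A$.

For $x\in Y$, let $\Phi_x$ be the set of roots that vanish on $x$. Let $G_x\supset T$ be the connected subgroup with these roots, and $W_x$ its Weyl group. The automorphism group of the induced $\widetilde G$-bundle $\xi_x$ has identity component $G_x$ and component group $\operatorname{Stab}_W(x)/W_x$ [FGL].

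**Lemma 2.5.** *Let $\hat x\in\widehat Y\setminus0$ lie over $x$. Its stabilizer in $W$ is $W_x$. Near its image in $\mathbb A$, the map $\theta$ is analytically isomorphic to*
$$[\mathfrak g_x/G_x]\times\mathbb C\longrightarrow \mathfrak t/W_x\times\mathbb C$$
*near the origin.*

*Proof.* The group $\operatorname{Aut}\xi_x$ acts on the fiber of $\mathcal L$ by a character $\epsilon$. Some section of a positive power of $\mathcal L$ is nonzero at $\xi_x$, so $\epsilon$ has finite order. Hence $\epsilon$ is trivial on $G_x$, and $W_x$ fixes $\hat x$.

Since $\mathbb A$ is smooth, the stabilizer of $\hat x$ is generated by reflections $s_\alpha$, by the Chevalley–Shephard–Todd theorem. Coroots are primitive in $\Lambda$, so $s_\alpha x=x$ implies $\alpha\in\Phi_x$. This proves the first claim, and it shows that $\ker\epsilon=G_x$.

By Luna's slice theorem, $\mathcal B$ is locally the quotient of $H^1(\operatorname{ad}\xi_x)\cong\mathfrak g_x$ by $\operatorname{Aut}\xi_x$. So $\widehat{\mathcal B}$ is locally the quotient of $\mathfrak g_x\times\mathbb C^*$, where the component group acts freely on the second factor. $\square$

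Let $\Delta\subset\mathbb A$ be the branch divisor of $\widehat Y\to\mathbb A$. Let $\Delta_2\subset\Delta$ consist of $0$ and the points with $|W_x|>2$. It has codimension two in $\mathbb A$, and $\Delta\setminus\Delta_2$ is smooth.

The finite group $\Gamma=H^1(E,Z)$ acts on $\mathcal B$ by twisting. The lifts of its elements to $\mathcal L$ form a central extension
$$1\to\mathbb C^*\to\widehat\Gamma\to\Gamma\to1 .$$
This group acts on $\mathbb A$ and preserves $\Delta$ and $\Delta_2$. It is reductive, so we may choose the homogeneous coordinates of $\mathbb A$ to make the action linear. If $G$ is simply connected, then $\widehat\Gamma=\mathbb C^*$.

## 3. Connectivity of the family of bundles with given spectral data

In this section $X=B\times E$ is a product of elliptic curves, and $f$ is the class of a fiber of $X\to B$. We write the Künneth components of a class $w$ as
$$w_E\in H^2(E,Z),\qquad w_{\rm mix}\in H^1(B,\Gamma),\qquad w_B\in H^2(B,Z)=Z .$$
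We only consider bundles with $w_E=0$.

A *spectral datum* $(F,a)$ consists of a $\widehat\Gamma$-torsor $F$ on $B$ and a section $a$ of the associated vector bundle $\mathbb V_F$ with fiber $\mathbb A$. It is *transversal* if $a$ avoids $\Delta_2$ and meets $\Delta$ transversally.

Let $B'$ be a connected component of the étale cover $F/\mathbb C^*$ of $B$. On $B'$ the torsor $F$ reduces to $\mathbb C^*$. So $\mathbb V_F$ pulls back to $\bigoplus_i\mathcal N^{g_i}$ for a line bundle $\mathcal N$. Put
$$k(F)=\deg\mathcal N/\deg(B'/B).$$
The summand of $\mathbb V_F$ of weight $m$ is then semistable of slope $m\,k(F)$.

Every bundle $P$ has a spectral datum. Locally on $B$ it lifts to $\widetilde G$, and the classes of lifts form a $\Gamma$-torsor with class $w_{\rm mix}$. The automorphism group $Z$ of a lift acts trivially on $\mathcal L$, as one sees at the trivial bundle. So the lifts together with a trivialization of $\mathcal L$ form a $\widehat\Gamma$-torsor $F$, and $\theta$ gives a section $a$. The relation $\mathcal L^{2h^\vee}=\det R\Gamma(\operatorname{ad})^{-1}$ and the Riemann–Roch theorem give $k(F)=k(P)$.

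**Theorem I.** *Let $(F,a)$ be a transversal spectral datum with $k(F)>0$, and let $z\in Z$. There are bundles with this datum and $w_B=z$, and they are the members of one holomorphic family parametrized by a vector space. Every rational reduction of such a bundle has $\zeta\cdot f<0$.*

**Outline of the proof of theorem I.** Bundles on elliptic fibrations were described by spectral data in [FMW]. As for Higgs bundles [DG], the bundles with a fixed datum are obtained from one of them by twisting with torsors under a commutative group scheme $J$ on $B$. We first show that $J$ has monodromy $W$. We then count the components of the space of $J$-torsors, following the method used for the Hitchin fibration in [Fa, N].

### 3.1 The cameral curve

The section $a$ maps $B'$ to $[(\mathbb A\setminus0)/\mathbb C^*]$. Let $C\to B'$ be the pullback of the $W$-cover $Y$ of this stack.

**Lemma 3.1.** *The curve $C$ is smooth and connected. For each root length, $a$ meets $\Delta$ at a point with $\Phi_x=\{\pm\alpha\}$ and $\alpha$ of that length.*

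*Proof.* Smoothness follows from transversality. Let $\widehat B'$ be the affine cone over $(B',\mathcal N)$. The section $a$ defines an equivariant map $\widehat B'\to\mathbb A$ that sends only the vertex to $0$. Hence
$$C=\big((\widehat B'\times_{\mathbb A}\widehat Y)\setminus0\big)/\mathbb C^* .$$
This is an intersection of $r+1$ ample divisors in the irreducible projective variety $((\widehat B'\times\widehat Y)\setminus0)/\mathbb C^*$, which has dimension $r+2$. It is connected by Grothendieck's theorem [Gr, XIII].

The part of $\Delta$ that comes from the roots of one length has a homogeneous equation of positive degree. This equation pulls back to a section of a positive power of $\mathcal N$, which must have a zero. $\square$

### 3.2 Proof of theorem I

We use the classical topology on $B$. To an open set $U$ we attach the category of bundles on $U\times E$ together with an identification of their spectral datum with $(F,a)|_U$. By lemma 2.5, its objects are locally the maps $U\to[\mathfrak g_x/(G_x/Z)]$ that lift a given map to $\mathfrak t/W_x$.

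Let $j:B^\circ\hookrightarrow B$ be the complement of $a^{-1}(\Delta)$. Over $B^\circ$ there is locally one object up to isomorphism, and its automorphisms are the holomorphic maps to $T/Z$.

At the other points $\mathfrak g_x$ is the sum of $\mathfrak{sl}_2$ and a center. An object is given there by a map to $\mathfrak{sl}_2$ with prescribed determinant, and this determinant has a simple zero. Such a map vanishes nowhere, so it is locally conjugate to the companion matrix. Its centralizer is a smooth commutative group scheme.

Thus our categories form a gerbe, banded by a smooth commutative group scheme $J$. Let $J^0$ be its fiberwise identity component and $\mathfrak j$ its Lie algebra. Let $\underline\Lambda$ be the local system of cocharacters of $J$ on $B^\circ$. A point of $C$ identifies the corresponding fiber of $\underline\Lambda$ with $\Lambda_G$. By lemma 3.1, the monodromy group of $\underline\Lambda$ is therefore $W$. We have the exponential sequence
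$$0\to j_*\underline\Lambda\to\mathfrak j\to J^0\to0,$$
and $J/J^0$ has finite support.

Since $\mathfrak j$ is a vector bundle on a curve, these facts give $H^2(B,J)=0$. So the gerbe has a global object, and all others are its twists by $H^1(B,J)$. They also give a surjection
$$(\Lambda_G)_W=H^2(B,j_*\underline\Lambda)\longrightarrow\pi_0:=H^1(B,J)/\exp H^1(B,\mathfrak j).$$
The twists by one class in $\pi_0$ form a holomorphic family over $H^1(B,\mathfrak j)$. It remains to show that $w_B$ maps $\pi_0$ bijectively to $Z$.

Take a point of $B$ with $\Phi_x=\{\pm\alpha\}$. The element $\alpha^\vee(-1)$ is central in $G_x$, so it is a section of $J$ on a disc around the point. Use it as a transition function on the punctured disc. The resulting $J^0$-torsor is trivial as a $J$-torsor. Its class in $(\Lambda_G)_W$ is $\pm\alpha^\vee$, because going around the point changes the logarithm $\alpha^\vee/2$ into $-\alpha^\vee/2$.

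By lemma 3.1 all root lengths occur, so all coroots map to zero in $\pi_0$. Hence $|\pi_0|\le|\Lambda_G/\Lambda|=|Z|$. On the other hand, let $t$ be a coordinate at a point of $B^\circ$, and let $\lambda\in\Lambda_G$. Regluing by $t^\lambda$ changes $w_B$ by the class of $\lambda$. So $w_B:\pi_0\to Z$ is onto, and hence bijective.

Finally, take a rational reduction of one of these bundles. For general $b\in B$, the restriction $\operatorname{ad}P_b$ is the sum of $\mathfrak j_b\otimes\mathcal O_E$ and nontrivial line bundles of degree zero. In particular $\zeta\cdot f\le0$.

Suppose that $\zeta\cdot f=0$. Then the nilradical $\mathcal Q_b^\perp$ has degree zero, so it is a direct summand of $\operatorname{ad}P_b$. It has no nonzero sections, because the elements of $\mathfrak j_b$ are semisimple. Its dual $\operatorname{ad}P_b/\mathcal Q_b$ then has none either, so $\mathfrak j_b\subset H^0(\mathcal Q_b)$. The sum of the roots of $\mathfrak j_b$ in $\mathcal Q_b^\perp$ is now a nonzero weight fixed by the monodromy group $W$. This is impossible. $\square$

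## 4. Irreducibility of the moduli space for abelian surfaces

In this section we prove theorem II.

We first recall why the exceptional space is empty. There a stable bundle lifts to $SL_n$ or $Sp_{2r}$, and so gives a polystable vector bundle with $c_1=0$ and $c_2=1$. Remove its summands that lie in $\operatorname{Pic}^0(X)$, and call the rest $V$. All twists of $V$ by $\operatorname{Pic}^0(X)$ have $H^0=H^2=0$. So the Fourier–Mukai transform of $V$ is a line bundle with $c_1=0$ and $\operatorname{ch}_2=-\operatorname{rank}V\ne0$, which is absurd.

From now on $k\ge1$, and we exclude this case.

**Outline of the proof of theorem II.** As in the case of sheaves [Y], we begin with an elliptic surface. In section 4.1 we show that the bundles with a fixed spectral datum form an isotropic family. This is the analogue of the corresponding property of the Hitchin fibration [Fa]. It forces every component of the moduli space to contain bundles with a general datum. In section 4.2 we check that a general datum is transversal, and apply theorem I. In section 4.3 we vary the flat metric, and in section 4.4 we let the polarization lie on a wall.

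### 4.1 The main lemma

**Lemma 4.1.** *Let $P$ be a family of bundles on $B\times E$ over a smooth variety $S$. Suppose that all its members have spectral datum isomorphic to a fixed $(F,a)$ with $a\neq0$. Then $\tau_{\operatorname{ad}P}=0$.*

*Proof.* If $a(b)\ne0$, the restriction of $\operatorname{ad}P_s$ to the fiber over $b$ is semistable. Its Jordan–Hölder factors are determined by $a(b)$. So there is a curve $\Sigma\subset B\times\widehat E$, independent of $s$, such that
$$H^*(E,\operatorname{ad}P_{s,b}\otimes L)=0\qquad\text{for }(b,L)\notin\Sigma .$$
The Fourier–Mukai transform of $\operatorname{ad}P$ along $E$ is therefore supported on $S\times\Sigma$. Its class in rational $K$-theory comes from $S\times\widetilde\Sigma$, where $\widetilde\Sigma$ is the normalization of $\Sigma$.

Apply the inverse transform and the Grothendieck–Riemann–Roch theorem. We find that $\operatorname{ch}(\operatorname{ad}P)$ is the composite of a correspondence from $S$ to $\widetilde\Sigma$ and a correspondence from $\widetilde\Sigma$ to $X$. The second one pulls $\sigma$ back to an element of $\bigoplus_qH^q(\widetilde\Sigma,\Omega^{q+2})=0$. $\square$

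### 4.2 A particular case

Fix the oriented real torus $\mathbb T=\mathbb R^4/\mathbb Z^4$ and the type $(w,k)$. We can split $\mathbb T=B\times E$ so that $w_E=0$, as follows.

- If $Z$ is cyclic, lift $w$ to an integral alternating form. In a suitable basis it is $d_1e_1^*\wedge e_2^*+d_2e_3^*\wedge e_4^*$. Let $E$ be spanned by $e_1,e_3$ and $B$ by $e_2,e_4$. In this case $w=w_{\rm mix}$.
- Otherwise $Z=(\mathbb Z/2)^2$. For $0\ne v\in\mathbb F_2^4$ the kernel of $w(v,\cdot)$ has dimension at least two. This gives an isotropic plane, which lifts to a direct summand of $\mathbb Z^4$.

Make $B$ and $E$ into nonisogenous elliptic curves, compatibly with the orientation. Then $\operatorname{NS}(X)$ is a hyperbolic plane and there are finitely many walls. We call $H$ *suitable* if no wall meets the ray $H+\mathbb R_{\ge0}f$.

The next lemma is only needed for $k=1$. The special point in its proof also underlies the nontrivial commuting triples of [BFM].

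**Lemma 4.2.** *If $G$ is not of type $A$ or $C$, then the subspace $\mathbb A'\subset\mathbb A$ of weights $\ge2$ is not contained in $\Delta$.*

*Proof.* It suffices to find $x\in Y$ with $\Phi_x=\emptyset$ that is fixed by some $u\ne1$ in $W$. Indeed, $u$ then acts nontrivially on the fiber of $\Theta$ at $x$, by lemma 2.5. So all invariant sections of $\Theta$ vanish at $x$, and $x$ gives a point of $\mathbb A'\setminus\Delta$.

The Dynkin diagram contains a subdiagram of type $G_2$, $B_3$ or $D_4$. Let $\Phi'$ be its root system and $\Lambda'$ its coroot lattice. Its Weyl group has an element $u$ that acts as $-1$ on $\Lambda'$.

A point $x_0\in\widehat E[2]\otimes\Lambda'$ is a homomorphism from the weight lattice of $\Phi'$ to $\widehat E[2]$. We choose it to be nonzero on every root of $\Phi'$:

- For $G_2$, take any surjection.
- For $B_3$, send the standard weights $e_1,e_2,e_3$ to the three nonzero elements, and $\frac12\sum e_i$ to $0$.
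- For $D_4$, send $e_1,\dots,e_4$ to the four elements, and $\frac12\sum e_i$ to $0$.

Let $\Lambda''\subset\Lambda$ be the annihilator of $\Phi'$. No root outside $\Phi'$ vanishes on it. So $x=x_0+x_1$ has the required properties for general $x_1\in\widehat E\otimes\Lambda''$. $\square$

**Proposition 4.3.** *Let $F$ be a $\widehat\Gamma$-torsor that lifts $w_{\rm mix}$, with $k(F)=k$. A general section of $\mathbb V_F$ is transversal.*

*Proof.* A semistable bundle on an elliptic curve is generated by its sections if its slope is greater than $1$. If its slope is $1$, it is generated outside a finite set.

Over the open set where $\mathbb V_F$ is generated, the evaluation map is smooth. There a general section avoids $\Delta_2$ for dimension reasons, and is transversal to $\Delta$ by generic smoothness. This settles the case $k>1$.

For $k=1$ it is enough to show that, at each remaining point, the image of evaluation is not contained in $\Delta$. This image contains $\mathbb A'$, so lemma 4.2 applies outside types $A$ and $C$.

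In types $A$ and $C$ we have $w_{\rm mix}=w\ne0$. After a twist by a line bundle of degree $-1$, the torsor $F$ has a flat unitary connection. Decompose $\mathbb A=\bigoplus\mathbb A_\chi$ into eigenspaces for its holonomy. Then
$$\mathbb V_F=\bigoplus_\chi\mathbb A_\chi\otimes\mathcal O_B(b_\chi)$$
with distinct points $b_\chi$. The holonomy has nontrivial image $\Gamma'\subset\Gamma$. The spaces $\mathbb P(\mathbb A_\chi)$ are the components of the fixed locus of $\Gamma'$ in $Y/W$. We must show that $\Gamma'$ acts nontrivially on $Y/W$, so that there are at least two such components, and that none of them lies in $\Delta$.

For $SL_n$, the space $Y/W$ is a complete linear system of degree $n$ on $\widehat E$. The group $\Gamma'$ acts by translations, and $\Delta$ consists of the nonreduced divisors. An invariant divisor is the pullback of a divisor on $\widehat E/\Gamma'$, and the latter moves to a reduced divisor in its linear system.

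For $Sp_{2r}$, we have $Y/W=\operatorname{Sym}^r\mathbb P^1$ with $\mathbb P^1=\widehat E/\pm1$, and $\Gamma$ acts on $\mathbb P^1$ as the Klein four-group. Here $\Delta$ consists of the divisors that are nonreduced or contain one of the four branch points. The branch points have trivial stabilizers, and all stabilizers have order at most two. An invariant divisor is thus a reduced sum of nonfree orbits plus a pullback from $\mathbb P^1/\Gamma'$. Moving the second part to general position takes the divisor out of $\Delta$. $\square$

**Proposition 4.4.** *For suitable $H$, the space $\mathfrak M_H(w,k)$ on $B\times E$ is nonempty and connected.*

*Proof.* The bundles of theorem I have $\zeta\cdot f\le-1$ for every reduction, and for each bundle $\zeta\cdot H$ is bounded above. So each is stable for $H+Nf$ with $N\gg0$. Those of type $(w,k)$ are then $H$-stable, by lemma 2.3.

Since $H^2(B,\mathcal O^*)=0$, the class $w_{\rm mix}$ lifts to $\widehat\Gamma$. The lifts differ by line bundles, so their invariants $k(F)$ fill a coset of $\mathbb Z$. When $k(F)>1$, transversal data exist by the proof of proposition 4.3. Theorem I then shows that $(w,k(F))$ is a type. Hence $k$ belongs to this coset. Proposition 4.3 and theorem I now show that $\mathfrak M_H(w,k)\ne\emptyset$.

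The lifts with $k(F)=k$ are the twists of one of them by $\operatorname{Pic}^0(B)$, and each has $h^0(\mathbb V_F)=h^\vee k$. So all the spectral data in question are parametrized by a vector bundle $\mathcal A$ over $\operatorname{Pic}^0(B)$. It is irreducible of dimension $h^\vee k+1$. The weighted action of $\mathbb C^*$ on $\mathcal A$ preserves the isomorphism class of a datum.

Let $U$ be a small connected étale chart of any component of $\mathfrak M_H(w,k)$. Its spectral data are given by a morphism $\varphi:U\to\mathcal A$. An $H$-stable bundle is stable for all $H+Nf$ with $N\ge0$. It is therefore semistable on the general fiber, so $a\ne0$. Consider the map
$$U\times\mathbb C^*\to\mathcal A,\qquad (u,t)\mapsto t\cdot\varphi(u).$$
Each of its fibers maps quasi-finitely to $U$. The image is isotropic by lemma 4.1, so the fiber has dimension at most $h^\vee k$. The source has dimension $2h^\vee k+1$, so the map is dominant.

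Any two components therefore contain bundles with the same transversal datum. By theorem I these bundles lie in one connected family of stable bundles. So the two components coincide. $\square$

### 4.3 General flat metric

We now use chains of twistor lines, a method applied to moduli of sheaves in [PT].

A flat conformal structure on $\mathbb T$ is the same as a positive 3-plane $\Pi\subset H^2(\mathbb T,\mathbb R)$, namely its space of selfdual classes. An oriented 2-plane in $\Pi$ is the period of a complex structure for which the metric is Kähler. Let $M(\Pi)$ be the space of ASD connections of type $(w,k)$ with finite stabilizer.

We call a vector or a subspace of $H^2(\mathbb T,\mathbb R)$ *general* if it is orthogonal to no nonzero integral class. The general vectors are dense in a general subspace.

**Proposition 4.5.** *If $\Pi$ is general, then $M(\Pi)$ is nonempty and connected.*

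*Proof.* Suppose that $\Pi$ and $\Pi'$ share a general 2-plane. Its complex structure has $\operatorname{NS}=0$. A bundle is then stable exactly when it has no rational reduction, and this does not involve the Kähler class. So $M(\Pi)$ and $M(\Pi')$ are homeomorphic.

Let $\Pi_0$ be any positive 3-plane. Choose neighborhoods $\Omega_1,\Omega_2,\Omega_3$ of the vectors of a basis, so small that every triple in $\Omega_1\times\Omega_2\times\Omega_3$ spans a positive 3-plane. Two general 3-planes near $\Pi_0$ have bases of general vectors in this product. Replacing one basis vector at a time joins them by a chain in which consecutive terms share a general 2-plane.

The positive 3-planes form a connected space, and the general ones are dense in it. So $M(\Pi)$ is the same up to homeomorphism for all general $\Pi$. A suitable polarization of irrational slope on $B\times E$ gives a general $\Pi$, and proposition 4.4 applies to it. $\square$

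### 4.4 Arbitrary polarization (proof of theorem II)

Let $(X,H)$ be given. Choose a polarization $H'$ orthogonal to no nonzero class of $\operatorname{NS}(X)$. Take it so close to $H$ that every wall meeting $[H,H']$ contains $H$.

By proposition 4.5, $\mathfrak M_{H'}(w,k)$ is nonempty and irreducible. By lemma 2.3, it contains $\mathfrak M_H(w,k)$ as an open substack. The same lemma shows that its members are stable on all of $(H,H']$, so they are $H$-semistable. We assume that none of them is $H$-stable, and deduce that $k<1$.

*The Levi bundle.* Call a rational reduction to $Q$ *admissible* if all characters of $Q$ give line bundles of $H$-degree zero. By assumption, every member of $\mathfrak M_{H'}(w,k)$ has such a reduction. Reductions form countably many algebraic families. So there is a nonempty étale chart $S\to\mathfrak M_{H'}(w,k)$ that carries a family of admissible reductions. Choose one with $Q$ minimal.

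Let $L$ be the Levi quotient of $Q$. Write its Lie algebra as $\mathfrak l=\mathfrak z\oplus\bigoplus_i\mathfrak l_i$, with simple factors $\mathfrak l_i$ and center $\mathfrak z$ of dimension $s\ge1$. Bundles with reductive structure group extend across the closed points of a regular surface. So after shrinking $S$ we get a family of $L$-bundles $P_L$ on all of $X$.

Its very general member is $H$-stable. Indeed, a reduction of $P_L$ to a maximal parabolic subgroup refines the reduction of $P$. If it has nonnegative degree, the semistability of $\operatorname{ad}P$ forces the refinement to be admissible. By countability and the minimality of $Q$, a very general member has no such refinement.

Put $n_i=c_2(P_L(\mathfrak l_i))$, which is nonnegative by Bogomolov's inequality. For a stable member we have
$$h^1(\operatorname{ad}P_L)=2s+\sum_i n_i .$$

*The singular points.* Filter $\mathfrak g$ by $Q$-submodules so that the unipotent radical acts trivially on the quotients. This gives a filtration of $\operatorname{ad}P$ by saturated subsheaves, and an exact sequence
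$$0\to\operatorname{gr}(\operatorname{ad}P)\to P_L(\mathfrak g)\to\mathcal T\to0 .$$
After a further étale base change, $\mathcal T$ is supported on the disjoint graphs of maps $p_1,\dots,p_N:S\to X$. Let $m_1,\dots,m_N>0$ be its lengths there.

We claim that $m_j\ge2h^\vee$. Since $Q/L$ is contractible, $P$ is smoothly isomorphic to $P_L\times^LG$ wherever the reduction is defined. On a small sphere around $p_j$, this isomorphism gives an element of $\pi_3(G)=\mathbb Z$.

The image of this element in $\pi_3(GL(\mathfrak g))=\mathbb Z$ is $\pm m_j$. To see this, assemble local free resolutions of the graded pieces into a resolution of $\operatorname{ad}P$. Scaling the off-diagonal part of the differential to zero is a homotopy. In $K$-theory with support at $p_j$, it takes the difference class of the two bundles to the class of $\mathcal T$. The map $\pi_3(G)\to\pi_3(GL(\mathfrak g))$ is multiplication by $2h^\vee$, so the claim follows.

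*Two inequalities.* Put $d=2h^\vee k$. We have
$$\operatorname{ch}_2(\operatorname{ad}P)=\operatorname{ch}_2(P_L(\mathfrak g))-\sum_jm_j[p_j].$$
So $\tau_{\operatorname{ad}P}$ is a linear combination of $\tau_{P_L(\mathfrak g)}$ and the forms $p_j^*\sigma$. The first factors through $H^1(\operatorname{ad}P_L)$, and each of the others has rank at most two. Since $\tau_{\operatorname{ad}P}$ has rank $d$, we get
$$d\le 2s+\sum_in_i+2N. \tag{1}$$

Let $\mu\in\mathfrak z_{\mathbb Q}\otimes\operatorname{NS}(X)$ be the first Chern class of $P_L$. It is nonzero because $P$ is $H'$-stable, and it is orthogonal to $H$. The Killing form of $\mathfrak g$ restricts to a multiple $\lambda_i$ of that of $\mathfrak l_i$. Here $\lambda_i\ge h^\vee/h_i^\vee$, where $h_i^\vee$ is the dual Coxeter number of $\mathfrak l_i$. Therefore
$$d=\sum_i\lambda_in_i-\frac12\sum_{\alpha\in\Phi}\alpha(\mu)^2+\sum_jm_j .$$
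The middle term is strictly positive by the Hodge index theorem.

The difference between the dual Coxeter number and the rank is as follows.

| $A_n$ | $B_n$ | $C_n$ | $D_n$ | $E_6$ | $E_7$ | $E_8$ | $F_4$ | $G_2$ |
|---|---|---|---|---|---|---|---|---|
| $1$ | $n-1$ | $1$ | $n-2$ | $6$ | $11$ | $22$ | $5$ | $2$ |

It is positive, and it does not increase on passing to a connected subdiagram. Hence $h^\vee-s\ge1$ and $h_i^\vee\le h^\vee-s$. It follows that
$$d>\frac{h^\vee}{h^\vee-s}\Big(\sum_in_i+2N\Big). \tag{2}$$

Combining (1) and (2) gives $d<2s+d(h^\vee-s)/h^\vee$. This means $d<2h^\vee$, that is, $k<1$, contrary to our hypothesis. So $\mathfrak M_H(w,k)$ is a nonempty open substack of an irreducible stack, and theorem II is proved. $\square$

*Proof of theorem 1.1.* Let $\Pi$ be the 3-plane of the metric. Take an integral class $c$ with $c^2>0$, and let $\omega$ be its orthogonal projection to $\Pi$. In the complex structure with Kähler class proportional to $\omega$, the class $c$ has type $(1,1)$. So the torus is an abelian surface $X$. The projection of $\omega$ to $\operatorname{NS}(X)_{\mathbb R}$ is a polarization that defines the same degrees as $\omega$. Now apply theorem II and the Kobayashi–Hitchin correspondence. $\square$
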